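\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\F{\mathcal F}\def\I{\mathcal I}\def\G{\mathcal G}\def\A{\mathcal A}
\def\X{\mathcal X}\def\Y{\mathcal Y}\def\eps{\varepsilon}
\DeclareMathOperator{\Div}{div}\DeclareMathOperator{\supp}{supp}

\title{Denjoy foliations by area-minimizing hypersurfaces\\ in smooth tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the conclusion of Denjoy's theorem fails for minimal foliations of smooth Riemannian tori. For every $n\ge1$ we construct a $C^\infty$ metric on $\T^{n+1}$ and a foliation by area-minimizing hypersurfaces of totally irrational slope with no dense leaf. Its minimal set is transversally a Cantor set and has measure zero. Thus, in the theory of Moser and Bangert, the gaps between recurrent minimizers of a smooth problem can be completely filled by non-recurrent minimizers. The proof iterates a two-step gluing procedure on foliations with a finite hierarchy of heteroclinic leaves.
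\end{abstract}

\section{Introduction}

By Denjoy's theorem, a $C^2$ foliation of the torus $\T^{n+1}$ by graphs of irrational slope has dense leaves. A foliation by minimal hypersurfaces of a smooth metric has smooth leaves, but in general it is only Lipschitz in the transverse direction. One may ask whether the equation satisfied by the leaves makes up for the missing regularity and forces them to be dense. We prove that it does not.

The question belongs to the extension of Aubry--Mather theory to elliptic problems, due to Moser \cite{Mo86} and Bangert \cite{Ba87,Ba89}; see \cite{CL} for the area functional. Call $\alpha\in\R^n$ \emph{totally irrational} if $\alpha\cdot k\notin\Z$ for all $k\in\Z^n\setminus\{0\}$. The recurrent minimizers of such a slope either foliate the torus or form a lamination with gaps, and both cases occur \cite{Mo88,BaGaps}. This leaves open whether, for smooth data, the gaps can be filled by non-recurrent minimizers. That alternative has to be set aside when one looks for non-minimizing solutions in the gaps; see \cite{LV,MR} for lattices and \cite{Ng} for related work on hypersurfaces.

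For twist maps, which correspond to $n=1$, the question is due to Mather. Herman \cite{He} gave examples of class $C^{3-\eps}$, and later work on irregular invariant curves includes \cite{Ar,AF,Wa,JF}. Our main concern is $n\ge2$, where we know of no earlier smooth example. This case cannot be reached by taking the product of a one-dimensional example with a torus, since the resulting slope is not totally irrational. Nor does it suffice to apply Sullivan's construction of metrics \cite{Su} to a Denjoy foliation. That construction loses a derivative, and the holonomy of such a foliation is never $C^{1+\beta}$ with $\beta>1/n$ \cite{DKN}.

Our main result, Corollary~\ref{C:main}, says that \emph{for every $n\ge1$ and a dense set of totally irrational $\alpha\in\R^n$, some $C^\infty$ metric on $\T^{n+1}$ has a foliation by area-minimizing graphs of slope $\alpha$ whose unique minimal set has measure zero.}

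We obtain this foliation as a limit of \emph{models}. In a model, all but countably many leaves are translates of a single smooth one-parameter family, and the translates are ordered lexicographically, as in Bangert's description of minimizers of rational slope \cite{Ba89}. We pass from one model to the next by a small change of the metric, in two steps.

\smallskip
\noindent\emph{Closing up the leaves.} We concatenate widely spaced translates of each noncompact leaf. This removes the compact leaves and makes the smooth family periodic under one long lattice vector. The resulting error can be confined to the region where the foliation is smooth, and there it is absorbed into the metric (Sec.~\ref{S:first}).

\smallskip
\noindent\emph{Pinning the periodic family.} We then make one member of the periodic family strictly stable, and replace the others by a continuum of heteroclinic leaves. Different periods of a leaf interact with an exponentially small strength $\eps$, and we pin with strength $\eps^{1-\delta}$. This is strong enough to prescribe the profile of the heteroclinic leaves, and so to keep a large wandering region. It is also weak enough for the change of metric to be small in a given $C^r$ norm (Sec.~\ref{S:second}).

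\smallskip
Several ingredients are borrowed. The scheme of fast approximations follows Anosov and Katok \cite{AK}, and Hall \cite{Ha} carried a wandering interval through rational approximations in his work on circle maps. Concatenations of heteroclinic solutions are studied in \cite{RS}. Our correction of the metric is a local form of Sullivan's calibration argument \cite{Su}.

In Sec.~\ref{S:limit} we pass to the limit. In Sec.~\ref{S:ex} we construct initial models and deduce examples for Riemannian tori and for Moser's class of integrands.

\tableofcontents

\section{Minimal foliations and models}

This section introduces the foliations that we iterate, together with the two tools used in each step: a correction of the metric and some estimates for Green functions.

\subsection{Invariant foliations and the correction of the metric}

We write points of $\R^{n+1}$ as $(x,y)\in\R^n\times\R$. The group $\Gamma=\Z^{n+1}$ acts on functions by translating their graphs: $T_{(k,l)}u(x)=u(x-k)+l$. For a metric $g$ on $\T^{n+1}$, the area of the graph of $u$ is $\int F(x,u,\nabla u)\,dx$, where
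\[
F(x,y,p)=\sqrt{Q(\nu,\nu)},\qquad \nu=\nu(p)=(-p,1),\qquad Q=(\det g)\,g^{-1}.
\]
Every smooth periodic positive definite $Q$ arises in this way, from $g=(\det Q)^{1/n}Q^{-1}$. We call such an $F$ \emph{Riemannian}. For any integrand we put $E_F(u)=F_y-\Div F_p$, and $u$ is \emph{minimal} if $E_F(u)=0$.

An \emph{invariant foliation} is a $\Gamma$-invariant set $\F$ of smooth functions whose graphs partition $\R^{n+1}$, and whose derivatives of each order $\ge1$ are bounded uniformly over $\F$. It is totally ordered, and $u\mapsto u(0)$ identifies it, in the $C^\infty_{\rm loc}$ topology, with $\R$.

\begin{remark}\label{R:order}
Let $c\mapsto u_c$, $c\in\R$, be a pointwise continuous family of functions with such bounds and with $\Gamma$-invariant image. Suppose that each $c\mapsto u_c(x)$ is locally strictly increasing outside a countable closed set. By continuity it is then strictly increasing everywhere. It is onto $\R$, because the image of the family is invariant under $u\mapsto u\pm1$. Hence the family is an invariant foliation.
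\end{remark}

Given $\F$ and $F$, define the \emph{slope field} $P$, the \emph{defect} $h$ and a vector field $Z$ by
\[
P(x,u(x))=\nabla u(x),\qquad h(x,u(x))=E_F(u)(x),\qquad Z=(-F_p,\,F-p\cdot F_p)\big|_{p=P},
\]
for $u\in\F$. For Riemannian $F$ one has $Z=Q\nu(P)/F(P)$. A \emph{box} is a set $\{(x,u_t(x)):x\in B,\ t\in I\}$, where $B$ is an open cube, $I$ is a bounded open interval, and $u_t$ is a smooth family of leaves with $\partial_tu_t>0$.

\begin{lemma}\label{L:correct}
Let $F$ be Riemannian. Suppose that $h$ is the sum of the $\Gamma$-translates of a smooth function $\tilde h$ with compact support in a box.
\begin{enumerate}
\item[(i)] There is a smooth field $\widetilde W$, compactly supported in the box, with $\Div\widetilde W=\tilde h$. In the coordinates $(x,t)$, the form $\iota_{\widetilde W}(dx\,dy)$ is obtained from $\tilde h\,dx\,dy$ by a linear operator which depends only on $B\times I$ and is bounded in every $C^r$.
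\item[(ii)] Let $W$ be the sum of the translates of $\widetilde W$. If $|W\cdot\nu(P)|<F(P)$ everywhere, then
\begin{equation}\label{E:correct}
F'^2=F^2-(Z\cdot\nu)^2+((Z-W)\cdot\nu)^2
\end{equation}
defines a Riemannian integrand $F'$, equal to $F$ outside $\supp W$, for which all leaves of $\F$ are minimal.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) All leaves solve $E_F(u)=h(x,u)$, and $h$ is smooth. So the difference of two leaves $u<u'$ is a positive solution of a uniformly elliptic linear equation with bounded coefficients. Harnack's inequality and the gradient estimate give $|\nabla u'-\nabla u|\le C(u'-u)$. Hence $P$ and $Z$ are Lipschitz. Wherever $P$ is differentiable,
\[
\Div Z=F_y-(\nabla_x+P\,\partial_y)\cdot\big[F_p(x,y,P)\big]=h .
\]
Therefore $\int\tilde h=\int_{\T^{n+1}}h=0$, and the Poincar\'e lemma with compact supports on $B\times I$ gives $\widetilde W$.

(ii) Since $Z$ is smooth in the box, \eqref{E:correct} is a smooth quadratic form in $\nu$. By Cauchy--Schwarz, $F^2-(Z\cdot\nu)^2$ is nonnegative and vanishes only on multiples of $\nu(P)$. As $(Z-W)\cdot\nu(P)>0$, the form \eqref{E:correct} is positive definite. Moreover $F'$ agrees with $(Z-W)\cdot\nu$ to first order at $p=P$. Its vector field is thus $Z-W$, and its defect is $h-\Div W=0$.
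\end{proof}

\subsection{Linear estimates}

Let $\X=C^{2,1/2}_b(\R^n)$ and $\Y=C^{0,1/2}_b(\R^n)$. We consider operators $L=-\Div(A\nabla)+q$, with $A$ symmetric and uniformly elliptic, and with all derivatives of the coefficients bounded. The linearization $L_u$ of $E_F$ at a leaf $u$ has this form. We call $L$ \emph{coercive} if $\int zLz\ge c_0\int z^2$ on $C_c^\infty(\R^n)$ for some $c_0>0$.

We use the ground state representation and the IMS localization formula. For $w>0$ and $\sum\theta_i^2=1$, they read
\begin{align}
\int zLz&=\int w^2A\nabla(z/w)\cdot\nabla(z/w)+\int\frac{Lw}{w}\,z^2,\label{E:ground}\\
\int zLz&=\sum_i\int\theta_iz\,L(\theta_iz)-\sum_i\int z^2A\nabla\theta_i\cdot\nabla\theta_i .\label{E:IMS}
\end{align}
Fix an open cube $B$ centered at $0$. For coercive $L$ and $a,b\in\R^n$ put
\[
G_a=L^{-1}\mathbf 1_{B+a},\qquad \kappa(a,b)=\int_{B+a}G_b=\kappa(b,a).
\]

\begin{lemma}\label{L:linear}
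Let $L$ be coercive. The constants below depend only on $B$, $c_0$ and the bounds on the coefficients.
\begin{enumerate}
\item[(i)] $L^{-1}$ preserves positivity and is bounded on $L^\infty$ and from $\Y$ to $\X$. Moreover
\[
ce^{-C|x-a|}\le G_a(x)\le Ce^{-c|x-a|},\qquad |\nabla G_a|\le CG_a .
\]
\item[(ii)] If $f\ge0$ is bounded and supported in $B+a$, then $L^{-1}f\ge c\,(\int f)\,G_a$, with $c$ independent of $c_0$.
\item[(iii)] $G_a(x)G_b(x)\le C\kappa(a,b)$ for all $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is standard, see \cite{Ag,GT}. Coercivity survives conjugation by $e^{\pm c|x-a|}$ for small $c$, which gives exponential decay in $L^2$ and uniqueness of bounded solutions. Local estimates and summation over cubes give the upper bounds. Positivity follows by testing with the negative part. The lower bound and the gradient bound follow from Harnack's inequality.

(ii) Let $\zeta\ge0$ be a test function and $z=L^{-1}\zeta$. The weak Harnack inequality \cite[Thm.~8.18]{GT} for nonnegative supersolutions gives
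\begin{equation}\label{E:weakH}
\int_{B+a}z\le C\inf_{B+a}z,
\end{equation}
with $C$ independent of $c_0$. Hence $\int\zeta L^{-1}f=\int fz\ge c(\int f)\int_{B+a}z=c(\int f)\int\zeta G_a$.

(iii) On $B+x$ we have $G_b\ge cG_b(x)$ and $G_x\le C$. Outside $B+x$, the function $G_b$ is a supersolution and $G_x$ is a solution. The maximum principle gives $G_b\ge cG_b(x)G_x$ everywhere. Integrating over $B+a$ yields $\kappa(a,b)\ge cG_b(x)\kappa(x,a)\ge cG_b(x)G_a(x)$.
\end{proof}

\subsection{Models}\label{Ss:models}

Let $\mathbf e=(e_0,\dots,e_n)$ be a basis of $\Gamma$ with dual basis $(\ell_0,\dots,\ell_n)$, and assume that $\ell_0(0,1)>0$. Its \emph{slope} is the vector $\alpha(\mathbf e)\in\mathbb Q^n$ defined by
\[
\ell_0(k,l)=\ell_0(0,1)\,\big(l-\alpha(\mathbf e)\cdot k\big).
\]
We order $\Gamma/\Z e_n$ lexicographically by $(\ell_0,\dots,\ell_{n-1})$.

\begin{definition}\label{D:model}
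A \emph{model of type $\mathbf e$} consists of a Riemannian integrand $F$, an invariant foliation $\F$ by minimal graphs, and leaves $u_t$, $t\in\R$, with the following properties.
\begin{enumerate}
\item[(M1)] The map $t\mapsto u_t-u_0$ is smooth into every $C_b^m(\R^n)$. Moreover $w_t:=\partial_tu_t>0$ and $u_{t+1}=T_{e_n}u_t$.
\item[(M2)] If the class of $\gamma$ in $\Gamma/\Z e_n$ is positive, then $T_\gamma u_t>u_{t'}$ for all $t,t'$.
\item[(M3)] All but countably many leaves have the form $T_\gamma u_t$. These leaves are called \emph{regular}.
\item[(M4)] There are $c,R>0$ such that $\int zL_{u_t}z\ge c\int z^2$ for $t\in[0,1]$ and all test functions $z$ supported in $\{|x|>R\}$.
\end{enumerate}
The \emph{cell} of the model is the open set $\{u_0(x)<y<u_1(x)\}$.
\end{definition}

The translates of the cell are disjoint and cover almost all of $\R^{n+1}$, so the cell has volume $1$. The regular leaves fill an open set $\Omega$. It is the disjoint union, over $\Gamma/\Z e_n$, of the translates of the region swept out by the $u_t$.

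We attach some auxiliary data to a model.
\begin{itemize}
\item A smooth periodic function $\rho\ge0$ with $\supp\rho\subset\Omega$, positive at $(0,u_t(0))$ for all $t$.
\item A number $\eta>0$ such that the set $\Sigma$ of points at vertical distance $\le2\eta$ from $\supp\rho$ lies in $\Omega$.
\item A cube $B$ such that $(x,u_t(x))\in\Sigma$ and $|t|\le10$ imply $x\in\frac12B$. It exists because $\Sigma/\Gamma$ is compact in $\Omega/\Gamma$.
\item A smooth function $\chi\ge0$, $\chi\not\equiv0$, supported in $\frac12B$.
\end{itemize}
We write $b_u=\rho(x,u)F(x,u,\nabla u)$ and $(\chi\otimes\chi)z=\chi\int\chi z$.

\begin{lemma}\label{L:local}
\begin{enumerate}
\item[(i)] The operators $L_u+b_u$, $u\in\F$, and $L_{u_t}+\chi$, $|t|\le10$, are uniformly coercive.
\item[(ii)] The operators $L_{u_t}+\chi\otimes\chi:\X\to\Y$, $|t|\le10$, have uniformly bounded inverses.
\end{enumerate}
\end{lemma}

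\begin{proof}
(i) Let $|t|\le10$ and let $b$ be $b_{u_t}$ or $\chi$. By (M4) and \eqref{E:IMS}, there is a large ball $D\supset B$ such that
\[
\int zL_{u_t}z\ge c\int z^2-C\int_Dz^2 .
\]
Since $L_{u_t}w_t=0$, formula \eqref{E:ground} and the Poincar\'e inequality for $z/w_t$ on $D$ give $\int z(L_{u_t}+b)z\ge c\int_Dz^2$. A convex combination of these two bounds gives coercivity. The bound for $L_u+b_u$ extends to regular leaves by translation, and to all leaves by density.

(ii) The operator is a compact perturbation of $L_{u_t}+\chi$ and is norm continuous in $t$, so it suffices to prove injectivity. If $z$ is in its kernel, then $(L_{u_t}+\chi)z$ has compact support, so $z$ decays exponentially. Pairing the equation with the bounded function $w_t$ gives $\int\chi z=0$. Thus $L_{u_t}z=0$, and \eqref{E:ground}, applied to cut-offs of $z$, shows that $z$ is a multiple of $w_t$. As $\int\chi z=0$, we get $z=0$.
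\end{proof}

\section{First step: closing up the leaves}\label{S:first}

In this section and the next we fix a model and let an integer $N$ tend to infinity. Put
\[
e'=Ne_1-e_0=(k',l'),\qquad x_i=ik',\qquad B_i=B+x_i,\qquad \chi_i=\chi(\cdot-x_i)\qquad(i\in\Z).
\]
Constants are independent of $N$. A quantity is \emph{bounded} if each of its derivatives, in $x$ and in the parameters $t,s,\sigma$ used below, is uniformly bounded. It is $o(1)$ if it tends to $0$ uniformly together with each of these derivatives.

We shall often interpolate. If a bounded quantity has supremum at most $\eps\le1$, then each of its derivatives is $O(\eps^{1-\delta})$ for every $\delta>0$, after the parameter range is slightly reduced. This follows from the Landau--Kolmogorov inequalities on lines and polarization, so it also holds for parameters in a Banach space.

\subsection{Concatenation}

Let $\Gamma_1=\ker\ell_0$, so that $\Gamma=\Gamma_1\oplus\Z e'$. Let $p_-$ and $p_+$ be the infimum and supremum of the $T_\gamma u_0$, $\gamma\in\Gamma_1$. These are $\Gamma_1$-invariant leaves. In particular they are not regular, and their graphs avoid $\Sigma$. By (M2) and (M3), $p_+=T_{e_0}p_-$.

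Let $\I=\{u\in\F:p_-<u<p_+\}$. Fix a compact interval $\I_0\subset\I$ which contains $T_{\pm2e_1}u_0$ and the $u_t$ with $|t|\le10$.

The projection $(k,l)\mapsto k$ maps $\Gamma_1$ isomorphically onto a lattice in $\R^n$. Let $\ell:\R^n\to\R$ be the linear form with $\ell(k)=\ell_1(k,l)$ on $\Gamma_1$. For $u\in\I_0$ and $\gamma\in\Gamma_1$ we have $T_\gamma u\to p_\pm$ as $\ell_1(\gamma)\to\pm\infty$. Therefore
\[
u(x)-p_\pm(x)\to0\quad\text{as }\ell(x)\to\mp\infty,
\]
uniformly in $u\in\I_0$ and with all $x$-derivatives.

Choose a smooth $\theta$, supported in $(-\frac23,\frac23)$ and equal to $1$ on $[-\frac13,\frac13]$, with $\sum_i\theta(\cdot-i)^2=1$. Note that $\ell(k')=N+O(1)$, and define
\[
\theta_i(x)=\theta\Big(\frac{\ell(x)}{\ell(k')}-i\Big),\qquad \hat u=\sum_i\theta_i^2\,T_{ie'}u\qquad(u\in\I_0).
\]
In the \emph{transition zone} $i+\frac14\le\ell(x)/\ell(k')\le i+\frac34$, both $T_{ie'}u$ and $T_{(i+1)e'}u$ are within $o(1)$ of $T_{ie'}p_-=T_{(i+1)e'}p_+$. Hence
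\begin{equation}\label{E:concat}
\hat u=T_{ie'}u+o(1)\ \text{ on }\supp\theta_i,\qquad E_F(\hat u)=o(1).
\end{equation}
A graph within $\eta$ of $\hat u$ avoids $\supp\rho$ over the transition zones. If $u=u_t$ with $|t|\le10$, such a graph meets $\supp\rho$ only over the cubes $\frac12B+x_i$.

\subsection{The periodic foliation}

For a function $a(x)$ and $K\ge0$, we use the penalized integrand
\[
F^{a,K}=\exp\!\Big(\tfrac K2\,\rho(x,y)\,(y-a(x))^2\Big)F .
\]
At $u=a$ its Euler--Lagrange operator takes the value $E_F(a)$. Its derivative there is $L_a+Kb_a$ with respect to $u$, and $-Kb_a$ with respect to $a$.

\begin{proposition}\label{P:first}
For large $N$ there are an invariant foliation $\F_1$, an increasing homeomorphism $\G:\I\to\F_1$ and a Riemannian integrand $F_1$ such that:
\begin{enumerate}
\item[(i)] $\G$ is $\Gamma_1$-equivariant and $T_{e'}\G(u)=\G(u)$;
\item[(ii)] $\G(u)-\hat u=o(1)$ on $\I_0$; the family $v_t:=\G(u_t)$ is smooth, $\partial_tv_t>0$, and $v_t-\hat u_t=o(1)$ for $|t|\le5$, including $t$-derivatives;
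\item[(iii)] the leaves of $\F_1$ are minimal for $F_1$, and $Q_1-Q\to0$ in $C^\infty(\T^{n+1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $u\in\I_0$ consider the equation
\begin{equation}\label{E:first}
E_{F^{\hat u,1}}(v)=0,\qquad v\in\hat u+\X .
\end{equation}
By \eqref{E:concat}, $\hat u$ solves it up to $o(1)$. The linearization $L_{\hat u}+b_{\hat u}$ is uniformly coercive, by \eqref{E:concat}, \eqref{E:IMS} and Lemma~\ref{L:local}(i). The implicit function theorem gives a solution $\G(u)$, unique in a ball of fixed radius $\le\eta$ about $\hat u$. For $u=u_t$ it depends smoothly on $t$, with bounded derivatives. Schauder estimates and interpolation give the estimates in (ii).

Uniqueness implies $T_{e'}\G(u)=\G(u)$. It also implies that $\G$ is continuous: if $u^j\to u$, any local limit of $\G(u^j)$ solves \eqref{E:first} and lies in the same ball.

Suppose that $\gamma\in\Gamma_1$ and $u,T_\gamma u\in\I_0$. Then $\ell_1(\gamma)$ is bounded, so $T_\gamma\hat u$ and $\widehat{T_\gamma u}$ differ only in the transition zones, and there by $o(1)$. The penalty vanishes in these zones, so uniqueness gives $\G(T_\gamma u)=T_\gamma\G(u)$. Thus $\G$ extends continuously and equivariantly to $\I$, and its image is $\Gamma$-invariant.

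Differentiating \eqref{E:first} at $t\in[0,1]$ gives $L\,\partial_tv_t=\sum_if_i$, where $L$ is coercive, $f_i$ is supported in $B_i$, and
\[
f_i=(b_{u_t}w_t)(\cdot-x_i)+o(1).
\]
By Lemma~\ref{L:linear}(ii), $L^{-1}f_i\ge(c-o(1))G_{x_i}>0$. Hence $\partial_tv_t>0$, for all $t$ by equivariance. By (M3) and Remark~\ref{R:order}, $\G$ is strictly increasing and $\F_1=\G(\I)$ is an invariant foliation.

It remains to prove (iii). The defect $h$ of $\F_1$ with respect to $F$ is supported in $\supp\rho$. Since $v_t\to u_t$ on $B$, this set is covered by the translates of the box $\{(x,v_t(x)):x\in B,\ |t|<2\}$. Choose $\vartheta\in C_c^\infty(-1,1)$ with $\sum_j\vartheta(\cdot-j)=1$, and let $\tilde h=\vartheta(t)h$ on this box. The region swept out by the $v_t$ has stabilizer $\Z e_n\oplus\Z e'$, so the translates of $\tilde h$ add up to $h$.

The coordinates $(x,t)$ of the box are uniformly smooth and nondegenerate, its diameter is bounded, and $\tilde h=o(1)$. Lemma~\ref{L:correct} now gives $F_1$.
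\end{proof}

\section{Second step: pinning the periodic family}\label{S:second}

We now replace the leaves $v_t$, $0<t<1$, by leaves that are heteroclinic between $v_0$ and $v_1$. Over each cube $B_i$, such a leaf will be close to one of the $v_t$, with $t$ depending on $i$.

\subsection{Reduction to an equation for sequences}

For a sequence $s\in[-2,3]^\Z\subset\ell^\infty$ put $a_s=\sum_i\theta_i^2v_{s_i}$. Then
\begin{equation}\label{E:as}
a_s=T_{ie'}u_{s_i}+o(1)\quad\text{on }\supp\theta_i,
\end{equation}
and $a_s=v_t$ if $s$ is constant equal to $t$.

Let $\widetilde L_0$ be the linearization of $E_{F_1}$ at $v_0$, plus $\sum_i\chi_i$. It is uniformly coercive, by \eqref{E:IMS} and Lemma~\ref{L:local}(i). Let $\kappa_0$ be its function $\kappa$, and define
\[
\eps=\max_{i\ne0}\kappa_0(0,x_i).
\]
By Lemma~\ref{L:linear}(i), $ce^{-CN}\le\eps\le Ce^{-cN}$. Fix $\delta\in(0,1)$. For $s,\sigma\in[-2,3]^\Z$ and $0\le K\le\eps^{1-\delta}$, consider the equation
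\begin{equation}\label{E:aux}
E_{F_1^{a_\sigma,K}}(U)+\sum_i\mu_i\chi_i=0,\qquad \mu_i:=\int\chi_i\,(U-a_s),
\end{equation}
for $U\in a_s+\X$. We write $L$ for the linearization of its first term with respect to $U$, and
\[
\widetilde L=L+\sum_i\chi_i,\qquad \A=L+\sum_i\chi_i\otimes\chi_i .
\]
For real $t,t'$ define
\[
\Lambda(t,t')=\Big(\int\chi w_t\Big)^{-1}\frac{\partial}{\partial t}\int\tfrac12\,b_{u_t}\,(u_t-u_{t'})^2\,dx .
\]
Then $\Lambda(t,t)=0$ and $\partial_1\Lambda(t,t)=\int b_{u_t}w_t^2\big/\int\chi w_t>0$.

\begin{lemma}\label{L:aux}
For large $N$, equation \eqref{E:aux} has a unique solution $U=U(s,\sigma,K)$ in a ball of fixed radius about $a_s$. It satisfies $U-a_s=o(1)$, and its derivatives in $(s,\sigma,K)$ are bounded. Along it, $\widetilde L$ is uniformly coercive, $\A^{-1}:\Y\to\X$ is uniformly bounded, and
\begin{equation}\label{E:dK}
\partial_K\mu_i=-\Lambda(s_i,\sigma_i)+o(1).
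\end{equation}
\end{lemma}

\begin{proof}
Let $\A_i$ be the translate by $x_i$ of $L_{u_{s_i}}+\chi\otimes\chi$, and suppose that $U-a_s=o(1)$. By \eqref{E:as}, $\A$ and $\A_i$ agree up to $o(1)$ on $\supp\theta_i$. The commutator $[\A_i,\theta_i]:\X\to\Y$ is $O(1/N)$, since $\theta_i=1$ on $B_i$. By Lemma~\ref{L:local}(ii), $\sum_i\theta_i\A_i^{-1}\theta_i$ is then a bounded left and right inverse of $\A$ up to errors of norm $o(1)$. Hence $\A$ is invertible and
\begin{equation}\label{E:param}
\A^{-1}=\sum_i\theta_i\A_i^{-1}\theta_i+o(1).
\end{equation}
As $a_s$ solves \eqref{E:aux} up to $o(1)$, the implicit function theorem gives $U$ and its bounds. The coercivity of $\widetilde L$ follows as for $\widetilde L_0$.

Now differentiate \eqref{E:aux} in $K$ and use \eqref{E:param}. Up to $o(1)$, the function $\partial_KU$ is given on $B_i$ by the translate of the solution $z$ of
\[
(L_{u_t}+\chi\otimes\chi)z=-E_{\Phi F}(u_t),\qquad t=s_i,\quad \Phi=\tfrac12\rho\,(y-u_{\sigma_i})^2 .
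\]
Pairing with $w_t$ gives $\int\chi z=-\Lambda(s_i,\sigma_i)$. This proves \eqref{E:dK} in the supremum norm, and interpolation gives the derivatives.
\end{proof}

\subsection{The interaction between periods}

The next lemma shows that $\eps$ measures the interaction between the cubes $B_i$ for all values of the parameters.

\begin{lemma}\label{L:coupling}
There are a constant $m_0$ and an integer $m=m(N)\in[1,m_0]$ with the following properties.
\begin{enumerate}
\item[(i)] For all $(s,\sigma,K)$, the function $\kappa$ of $\widetilde L$ satisfies
\[
\sum_{i\ne0}\kappa(0,x_i)\le C\eps,\qquad \kappa(0,x_{\pm m})\ge c\eps .
\]
\item[(ii)] $|\mu_i(s,\sigma,0)|\le C\eps$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{L:linear}(i) we can fix $m_0$ so that $\sum_{|i|>m_0}\kappa(0,x_i)<\eps$ for all these operators, including $\widetilde L_0$. The maximum defining $\eps$ is then attained with $|i|\le m_0$. By symmetry and periodicity of $\widetilde L_0$, it is attained at a pair $\pm m$. It remains to show that $\kappa(0,x_j)$ and $\kappa_0(0,x_j)$ are comparable for $|j|\le m_0$.

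The path $U(\lambda s,\lambda\sigma,\lambda K)$, $0\le\lambda\le1$, starts at $v_0$. Its derivative $\dot U$ is such that $\widetilde L\dot U$ is bounded and supported in $\bigcup B_i$. By Lemma~\ref{L:linear}(i) and Schauder estimates, $U-v_0$ and its first two derivatives are at most $C\sum_ie^{-c|x-x_i|}$. The same bound therefore holds for the differences between the coefficients of $\widetilde L$ and $\widetilde L_0$.

The operators $(1-\lambda)\widetilde L_0+\lambda\widetilde L$ are uniformly coercive. Along this segment, the formula for the derivative of an inverse and the bound $|\nabla G_a|\le CG_a$ give
\[
\Big|\frac{d}{d\lambda}\kappa(0,x_j)\Big|\le C\sum_i\int e^{-c|x-x_i|}\,G_0\,G_{x_j}\,dx .
\]
Each term is at most $C\kappa(0,x_j)$, by Lemma~\ref{L:linear}(iii). The terms with $|i|>i_0$ add up to at most $Ce^{-ci_0N}$, which is less than $\kappa(0,x_j)$ for a large fixed $i_0$. So $\log\kappa(0,x_j)$ has bounded derivative, and (i) follows.

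(ii) By periodicity we may take $i=0$. For a constant sequence $s$ and $K=0$, the solution is $U=v_{s_0}$ and $\mu=0$. Join this constant sequence to $s$ by a segment, along which $s_0$ is fixed. It suffices to show that $\int\chi_0\dot U=O(\eps)$.

Put $\Pi_i=\chi_i-\chi_i\otimes\chi_i$, so that $\A=\widetilde L-\sum_i\Pi_i$. Differentiating \eqref{E:aux} gives $\widetilde L\dot U=\Pi_0\dot U+f$, where $f$ is bounded and supported in $\bigcup_{i\neq0}B_i$. Write
\[
\dot U=z'+z'',\qquad z'=\widetilde L^{-1}f,\qquad z''=\widetilde L^{-1}\Pi_0\dot U .
\]
By (i) and interior estimates, $z'$ is $O(\eps)$ in $C^1(\supp\chi_0)$, and $z''$ is $O(\eps)$ in $C^1(\supp\chi_i)$ for $i\ne0$. Hence
\[
\A z''=\Pi_0z'-\sum_{i\ne0}\Pi_iz''=O(\eps)\quad\text{in }\Y .
\]
Thus $z''=O(\eps)$ everywhere, and $\int\chi_0\dot U=O(\eps)$.
\end{proof}

From now on we take $K=\eps^{1-\delta}$. By Lemma~\ref{L:coupling}(ii) and interpolation, every derivative of $\mu(s,\sigma,0)$ is $O(\eps^{1-\delta/2})$, which is $o(K)$. Integrating \eqref{E:dK}, we obtain
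\begin{equation}\label{E:mu}
\mu_i(s,\sigma,K)=-K\big(\Lambda(s_i,\sigma_i)+o(1)\big)\qquad\text{for } s,\sigma\in[-1,2]^\Z .
\end{equation}
We apply the implicit function theorem in $\ell^\infty$ to $\mu/K$. For $\sigma$ in a fixed neighborhood of $[0,1]^\Z$, it gives a unique $s=s(\sigma)$ within a fixed distance of $\sigma$ for which $\mu=0$. Moreover $s(\sigma)=\sigma+o(1)$. The function $U[\sigma]=U(s(\sigma),\sigma,K)$ therefore satisfies
\begin{equation}\label{E:true}
E_{F_1^{a_\sigma,K}}(U[\sigma])=0,\qquad U[\sigma]=a_\sigma+o(1).
\end{equation}
By uniqueness, $U[\sigma]=v_t$ when $\sigma$ is constant equal to $t$. Again by uniqueness, shifting $\sigma$ translates $U[\sigma]$ by $e'$, and coordinatewise convergence of $\sigma$ implies local convergence of $U[\sigma]$.

\subsection{The new model}

Let $M=m_0+1$. Choose a smooth function $\phi$, independent of $N$, with $\phi=0$ on $(-\infty,-M]$, $\phi=1$ on $[M,\infty)$ and $\phi'>0$ on $(-M,M)$. Put
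\[
U_\tau=U[\sigma],\qquad \sigma_i=\phi(\tau-i)\qquad(\tau\in\R).
\]
Then $U_{\tau+1}=T_{e'}U_\tau$. Moreover $U_\tau$ converges locally to $v_0$ as $\tau\to-\infty$, and to $v_1$ as $\tau\to+\infty$.

\begin{lemma}\label{L:monotone}
For large $N$:
\begin{enumerate}
\item[(i)] the operator $L$ along $U_\tau$ is coercive with constant $cK$;
\item[(ii)] $\partial_\tau U_\tau>0$ everywhere;
\item[(iii)] $\partial_\tau U_\tau\ge c\,\eps^\delta$ on $B$ for $|\tau|\le M+\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $Y$ be the derivative of $U(s,\sigma,K)$ with respect to $s$, at $s=s(\sigma)$, in the direction $(\dots,1,1,\dots)$. It is bounded. Since $U-a_s=o(1)$, we have $Y\ge c$ on every $B_i$. Differentiating \eqref{E:aux} and using \eqref{E:mu} gives
\begin{equation}\label{E:LY}
cK\sum_i\chi_i\le LY\le CK\sum_i\chi_i .
\end{equation}
So $\widetilde LY\ge0$, and hence $Y\ge0$. For a small fixed $c'>0$, the function $Y'=Y+c'K\widetilde L^{-1}1$ is positive and bounded, and
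\[
LY'=LY+c'K\Big(1-\sum_i\chi_i\,\widetilde L^{-1}1\Big)\ge c'K .
\]
Now (i) follows from \eqref{E:ground}.

(ii) Differentiating \eqref{E:true} gives
\[
L\,\partial_\tau U_\tau=K\sum_i\phi'(\tau-i)\,f_i,\qquad f_i=(b_{u_{\sigma_i}}w_{\sigma_i})(\cdot-x_i)+o(1),
\]
with $f_i$ supported in $B_i$. Put
\[
z=KL^{-1}\sum_i\phi'(\tau-i)\mathbf 1_{B_i}.
\]
This is a positive supersolution of $L$, since some $\phi'(\tau-i)$ is positive. The constant in Lemma~\ref{L:linear}(ii) does not depend on the coercivity constant. Therefore
\begin{equation}\label{E:z}
cz\le\partial_\tau U_\tau\le Cz .
\end{equation}

(iii) Let $j=-m$ if $\tau\le0$, and $j=m$ otherwise. Then $|\tau-j|\le M-\frac12$, so $\phi'(\tau-j)\ge c$. By the second relation in \eqref{E:true}, $\partial_\tau U_\tau\ge c$ on $B_j$. Hence $z\ge c$ on $B_j$.

Let $H=\widetilde L^{-1}(\chi_0Y)$. By Lemmas~\ref{L:linear} and \ref{L:coupling}(i), $H\ge c\eps$ on $B_j$. The same lemmas and \eqref{E:LY} give
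\[
Y-H=\widetilde L^{-1}\Big(LY+\sum_{i\ne0}\chi_iY\Big)\le C(K+\eps)\le CK\quad\text{on }B_0 .
\]
Since $H$ is positive and decays exponentially,
\[
0\le\int H\,Lz=\int z\,LH=\int\chi_0(Y-H)z-\sum_{i\ne0}\int\chi_iHz\le CK\int_{B_0}z-c\eps .
\]
By \eqref{E:weakH}, $\inf_{B_0}z\ge c\eps/K=c\eps^\delta$. Together with \eqref{E:z} this proves (iii).
\end{proof}

\begin{theorem}\label{T:step}
Consider a model $(F,\F)$ of type $\mathbf e$, a compact subset $\mathcal C$ of its cell, and $r\in\mathbb N$. For every large $N$ there is a model $(F',\F')$ of type
\[
\mathbf e'=(e_1,\dots,e_n,Ne_1-e_0)
\]
whose cell contains $\mathcal C$. As $N\to\infty$,
\[
\|Q'-Q\|_{C^r}\to0,\qquad \limsup\,\sup_{u\in\F'}\|\nabla u\|_\infty\le\sup_{u\in\F}\|\nabla u\|_\infty .
\]
\end{theorem}

\begin{proof}
\emph{The foliation.} The set $\mathcal C$ lies between $u_{t_1}$ and $u_{t_2}$ for some $0<t_1<t_2<1$. Choose $\phi$ with $\phi(0)<t_1$ and $\phi(1)>t_2$. As $N\to\infty$, $U_\tau\to u_{\phi(\tau)}$ locally uniformly. Hence $\mathcal C$ lies strictly between $U_0$ and $U_1$ for large $N$.

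By Lemma~\ref{L:monotone}(ii), the $U_\tau$ foliate the region between $v_0$ and $v_1$. Let $\F'$ be obtained from $\F_1$ by replacing the leaves $T_\gamma v_t$, $0<t<1$, with the $T_\gamma U_\tau$. It is an invariant foliation satisfying (M1) and (M3). The gradient bound follows from Proposition~\ref{P:first}(ii) and \eqref{E:true}.

For (M2), a positive class of $\Gamma/\Z e'$ has a representative $\gamma\in\Gamma_1$ with $(\ell_1,\dots,\ell_n)(\gamma)$ lexicographically positive. Then $T_\gamma u_0\ge u_1$, so $T_\gamma U_\tau>T_\gamma v_0\ge v_1>U_{\tau'}$.

\emph{The metric.} Choose $\zeta\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ near $0$. On the region swept out by the $v_t$ put
\[
\psi(x,y)=\tfrac12\,\rho(x,y)\sum_{j\in\Z}\zeta(t-j)\,(y-v_j(x))^2,\qquad y=v_t(x).
\]
Extend $\psi$ periodically, and by zero elsewhere. It is bounded in $C^\infty(\T^{n+1})$, because the coordinates $(x,t)$ are uniformly nondegenerate near $\supp\rho$. Let $F_2=e^{K\psi}F_1$.

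We compute the defect of $\F'$ with respect to $F_2$. A non-regular leaf of $\F'$ either avoids $\supp\rho$ or is a translate of $v_0$, along which $\psi$ vanishes to second order. In both cases it is minimal. Next, by \eqref{E:true},
\begin{equation}\label{E:agree}
F_2=F_1^{a_\sigma,K}\ \text{ near the graph of $U_\tau$, except over the cubes $\tfrac12B+x_i$ with $|\tau-i|<M$.}
\end{equation}
Indeed, for the other indices $\sigma_i\in\{0,1\}$, and $U_\tau=v_{\sigma_i}+o(1)$ on $B_i$. So the defect is the sum of the translates of a function $\tilde h$ with compact support in the box
\[
\{(x,U_\tau(x)):x\in B,\ |\tau|<M+\tfrac12\}.
\]
On this box $\tilde h=E_{F_2}(U_\tau)-E_{F_1^{a_\sigma,K}}(U_\tau)$, which is $O(K)$ with all derivatives in $(x,\tau)$.

The coordinate map of the box has bounded derivatives, and its Jacobian is at least $c\eps^\delta$ by Lemma~\ref{L:monotone}(iii). Passing to the coordinates $(x,y)$ thus costs a power of $\eps^{-\delta}$ in each $C^r$ norm, both for $W$ and for $Z$. Consequently the correction \eqref{E:correct} of $F_2$ has $C^r$ norm
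\[
O(K\eps^{-\delta n_r})=O(\eps^{1-\delta(n_r+1)}),
\]
where the exponent $n_r$ depends only on $r$. We take $\delta<1/(n_r+1)$ from the start. For large $N$, Lemma~\ref{L:correct} then gives a Riemannian $F'$ for which $\F'$ is minimal, and $\|Q'-Q\|_{C^r}\to0$.

\emph{Stability at infinity.} For $\tau\in[0,1]$, the graph of $U_\tau$ meets the translates of the box only over a bounded set. By \eqref{E:agree}, outside a bounded set the linearization of $E_{F'}$ at $U_\tau$ equals $L$. So (M4) follows from Lemma~\ref{L:monotone}(i).
\end{proof}

\section{Denjoy foliations as limits of models}\label{S:limit}

In this section we iterate Theorem~\ref{T:step}. The cyclic shift of the basis is what makes the limiting slope totally irrational.

\begin{theorem}\label{T:limit}
Consider a model of type $\mathbf e$ with metric $g_0$. There are a smooth metric $g$ on $\T^{n+1}$ arbitrarily $C^\infty$-close to $g_0$, a totally irrational $\alpha$ arbitrarily close to $\alpha(\mathbf e)$, and an invariant foliation $\F$ with the following properties.
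\begin{enumerate}
\item[(i)] The foliation is Lipschitz, and its leaves are smooth area-minimizing hypersurfaces of $(\R^{n+1},g)$.
\item[(ii)] For each leaf $u$, the function $u(x)-\alpha\cdot x$ is bounded, and the graph of $u$ projects injectively to $\T^{n+1}$.
\item[(iii)] The induced foliation of $\T^{n+1}$ has no dense leaf. It has a unique minimal set, which is transversally a Cantor set and has Lebesgue measure zero.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The slopes.} The dual basis of $\mathbf e'$ is
\[
(N\ell_0+\ell_1,\ \ell_2,\ \dots,\ \ell_n,\ -\ell_0).
\]
Hence $\alpha(\mathbf e')\to\alpha(\mathbf e)$ as $N\to\infty$. For $\gamma\neq0$, let $d(\gamma)$ be the least index $i$ with $\ell_i(\gamma)\ne0$. For fixed $\gamma$ and large $N$, the corresponding index for $\mathbf e'$ is
\begin{equation}\label{E:index}
d'(\gamma)=\max\{d(\gamma)-1,\,0\}.
\end{equation}

\emph{The iteration.} Enumerate $\Gamma\setminus\{0\}=\{\gamma_1,\gamma_2,\dots\}$. Starting from the given model, we construct models $(F^{j},\F^{j})$, $j\ge1$, with slopes $\alpha^j$. We also choose increasing compact sets $\mathcal C_j$ in their cells, of volume at least $1-2^{-j}$. Write $\omega^j(k,l)=l-\alpha^j\cdot k$. Given $r$ and a small $\eta_0>0$, at stage $j$ we apply Theorem~\ref{T:step} to $\mathcal C_j$, with $N$ so large that:
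\begin{itemize}
\item $\|Q^{j+1}-Q^j\|_{C^{r+j}}+|\alpha^{j+1}-\alpha^j|\le2^{-j}\eta_0$;
\item the bound on the gradients of the leaves increases by at most $2^{-j}$;
\item \eqref{E:index} holds for $\gamma_1,\dots,\gamma_j$;
\item $|\omega^{j+1}(\gamma_i)|\ge(1-2^{-j})|\omega^j(\gamma_i)|$ for $i\le j$.
\end{itemize}
Then $F^j$ converges in $C^\infty$ to a Riemannian integrand $F$, and $\alpha^j$ converges to some $\alpha$. By \eqref{E:index}, $\omega^j(\gamma_i)\ne0$ for $j\ge i+n$. By the last condition, the limit $\omega(\gamma_i)$ is nonzero too. Thus $\alpha$ is totally irrational.

(i) The leaves of all the $\F^j$ have a common gradient bound. By \cite[Thm.~13.1]{GT} and Schauder estimates, they have common bounds on all higher derivatives. Let $u^j(\cdot,y)$ be the leaf of $\F^j$ through $(0,y)$. Harnack's inequality gives, for $y<y'$ and $|x|\le R$,
\[
C_R^{-1}(y'-y)\le u^j(x,y')-u^j(x,y)\le C_R\,(y'-y).
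\]
A subsequence therefore converges to a Lipschitz invariant foliation $\F$ whose leaves are minimal for $F$. As in the proof of Lemma~\ref{L:correct}, its field $Z$ is Lipschitz and divergence free. Since $Z\cdot\nu\le\sqrt{Q(\nu,\nu)}$ for all $\nu$, with equality at $\nu(P)$, the form $\iota_Z(dx\,dy)$ calibrates the leaves. So they are area-minimizing.

(ii) If $\omega(\gamma)>0$, then $\omega^j(\gamma)>0$ for large $j$. By (M2) and (M3), $T_\gamma u\ge u$ on $\F^j$, and hence on $\F$. Applying this to $\pm\gamma$ gives
\[
|u(x)-u(x-k)-\alpha\cdot k|\le1\qquad(k\in\Z^n).
\]
So $u-\alpha\cdot x$ is bounded. It follows that $T_\gamma u=u$ implies $\omega(\gamma)=0$, that is, $\gamma=0$.

(iii) The $j$-th cell contains $\mathcal C_1$ and has vertical thickness at most $1$. After passing to a further subsequence, its two boundary leaves converge to leaves $u^-\le u^+$ of $\F$. The closed region between them contains every $\mathcal C_j$. Hence $\mathcal O=\{u^-<y<u^+\}$ has volume at least $1$. Its translates are disjoint, since a point in two of them would lie in the corresponding two translates of the $j$-th cell for large $j$. Thus $\mathcal O$ projects injectively onto an open saturated subset of $\T^{n+1}$ of full measure. A leaf meets this subset in at most one graph, so no leaf is dense.

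The holonomy on the circle $x=0$ consists of the commuting homeomorphisms $u(0)\mapsto u(k)$, $k\in\Z^n$, with rotation numbers $\alpha\cdot k$. Fix $k\ne0$. The corresponding homeomorphism has irrational rotation number, and all holonomy images of $(u^-(0),u^+(0))$ are wandering intervals for it. So it has a unique minimal set, which is a Cantor set disjoint from these intervals. By uniqueness, this set is invariant under the whole holonomy group. Its saturation is the unique minimal set of the foliation. It avoids the image of $\mathcal O$ and therefore has measure zero.
\end{proof}

\section{Examples}\label{S:ex}

We first show that models of every type exist, and then draw the consequences.

\subsection{Models from discrete planes}

\begin{proposition}\label{P:initial}
For every basis $\mathbf e$ of $\Gamma$ with $\ell_0(0,1)>0$ there is a model of type $\mathbf e$.
\end{proposition}

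\begin{proof}
\emph{Discrete planes.} Let $\phi$ be smooth, with $\phi=0$ on $(-\infty,-1]$, $\phi=1$ on $[1,\infty)$ and $\phi'>0$ on $(-1,1)$. Define $c_t:\Gamma\to[0,1]$ to be $1$ on the negative classes of $\Gamma/\Z e_n$ and $0$ on the positive classes, and put $c_t(je_n)=\phi(t-j)$.

Let $\mathcal K$ consist of the translates $c_t(\cdot-\gamma)$ and of the indicator functions of the proper nonempty initial segments of $\Gamma/\Z e_n$. There are countably many such segments. Under the pointwise order, $\mathcal K$ is a separable, Dedekind complete, densely ordered chain without endpoints, so it is a copy of $\R$. Each map $c\mapsto c(\gamma)$ is monotone and onto $[0,1]$, hence continuous.

Take $\vartheta\in C_c^\infty(\R^n)$ with $\vartheta\ge0$ and $\sum_k\vartheta(\cdot-k)=1$, and set
\[
a_c(x)=\sum_{k\in\Z^n}\vartheta(x-k)\sum_{l\in\Z}\big(c(k,l)-\mathbf 1_{\{l\le0\}}\big).
\]
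Each $c$ equals $1$ below some level of $\ell_0$ and $0$ above it. So the inner sums are finite, and the derivatives of $a_c$ are bounded uniformly in $c$. The map $c\mapsto a_c$ is continuous, equivariant and nondecreasing.

\emph{The foliation.} For $\lambda>0$ consider the integrands
\[
F^{[c]}=\lambda^{-1}\sqrt{1+\lambda\big(|p|^2+(y-a_c(x))^2\big)} .
\]
Their Euler--Lagrange operators extend smoothly to $\lambda=0$, where they become $-\Delta u+u-a_c$. For small $\lambda$, the implicit function theorem gives a unique solution $u^c$ near $a_c+(1-\Delta)^{-1}\Delta a_c$, and the linearization $L$ along it is uniformly coercive. By uniqueness, $c\mapsto u^c$ is continuous and equivariant.

Put $u_t=u^{c_t}$. For $t\in[0,1]$ we have $L\,\partial_tu_t=\partial_ta_{c_t}+O(\lambda)$, and the right side is supported in a fixed cube. Moreover $\partial_ta_{c_t}\ge0$, and its integral $\sum_j\phi'(t-j)$ is bounded away from zero. Lemma~\ref{L:linear}(ii) gives $\partial_tu_t>0$ for small $\lambda\ge0$. By Remark~\ref{R:order} the $u^c$ form an invariant foliation, and (M1)--(M3) hold.

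\emph{The metric.} Define $S$ by $S(x,u^c(x))=a_c(x)$. As a function of the leaf, $c(\gamma)$ equals $\phi(t)$ on $T_\gamma u_t$, and it is locally constant away from these leaves with $|t|\le1$. Hence $S$ is smooth. Outside the translates of the compact set
\[
D=\{(x,u_t(x)):x\in\supp\vartheta,\ |t|\le1\},
\]
we have $S(x,y)=a_c(x)$ near each point of the graph of $u^c$. Since $y-S$ is periodic,
\[
F=\lambda^{-1}\sqrt{1+\lambda\big(|p|^2+(y-S(x,y))^2\big)}
\]
is a Riemannian integrand. Its defect is supported in the translates of $D$. A partition of unity in $t$, as in Proposition~\ref{P:first}, writes the defect as the sum of the translates of a function with compact support in a box.

As $\lambda\to0$, the coordinates of this box and the defect converge smoothly. So the field $W$ of Lemma~\ref{L:correct} stays bounded, while $F\ge1/\lambda$. The lemma therefore applies for small $\lambda$. Along $u_t$, $t\in[0,1]$, the linearization for the corrected integrand equals $L$ outside a bounded set. This gives (M4).
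\end{proof}

\subsection{Riemannian tori}

Every rational vector is the slope of some basis $\mathbf e$. Combining Proposition~\ref{P:initial} with Theorem~\ref{T:limit}, we obtain our main result.

\begin{corollary}\label{C:main}
Let $n\ge1$. Every nonempty open subset of $\R^n$ contains a totally irrational $\alpha$ for which there are a $C^\infty$ metric on $\T^{n+1}$ and a foliation by area-minimizing graphs of slope $\alpha$ with no dense leaf. The unique minimal set of this foliation is transversally a Cantor set and has measure zero.
\end{corollary}

\begin{remark}
All leaves are diffeomorphic to $\R^n$. By Sacksteder's theorem \cite{Sa}, an exceptional minimal set of a $C^2$ foliation of codimension one on a closed manifold contains a leaf with nontrivial holonomy. So these foliations are not homeomorphic to any $C^2$ foliation. The construction does not allow one to prescribe $\alpha$, and it gives no information about analytic metrics.
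\end{remark}

\subsection{Integrands of quadratic growth}

Moser \cite{Mo86} considers periodic integrands that are uniformly convex and of quadratic growth in $p$. Let $\mathcal M_\alpha$ be the set of minimizers of slope $\alpha$ whose graphs have no self-intersections on the torus. Bangert \cite{Ba87} proved that $\mathcal M_\alpha$ is totally ordered when $\alpha$ is totally irrational. The recurrent elements of $\mathcal M_\alpha$ form the unique minimal set of the $\Gamma$-action on it.

\begin{corollary}
For every $n\ge1$ there are a $C^\infty$ integrand in Moser's class and a totally irrational $\alpha$ such that $\mathcal M_\alpha$ foliates $\T^{n+1}$, while its recurrent elements cover a set of measure zero.
\end{corollary}

\begin{proof}
Take $F$ and $\F$ from Corollary~\ref{C:main}. Let $\Xi(p)\ge0$ be smooth and convex, vanish on a ball containing all gradients of leaves, and equal $|p|^2$ minus a constant for large $|p|$. Then $F+\Xi$ belongs to Moser's class. Since $F+\Xi\ge F$, with equality along the leaves, we have $\F\subset\mathcal M_\alpha$. As $\mathcal M_\alpha$ is totally ordered and $\F$ fills $\R^{n+1}$, the two sets coincide. The last assertion is Theorem~\ref{T:limit}(iii).
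\end{proof}

\end{document}
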